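\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cdim}{Confdim}

\title{Cubulation and hyperbolicity of poorly connected groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

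\begin{document}
\maketitle

\begin{abstract}
We show that every hyperbolic group whose boundary has conformal dimension less than $2$ is virtually special. Nothing is assumed about torsion or finite quotients: such a group is automatically residually finite, and has a finite index subgroup with a quasiconvex hierarchy. We also show that a finitely presented group with logarithmic separation profile and no infinite torsion subgroup must be hyperbolic.
\end{abstract}

\section{Introduction}

The following invariant records how hard it is to cut the finite pieces of a graph.

\begin{definition}[Benjamini--Schramm--Tim\'ar \cite{BST}]
The \textbf{separation profile} $\sep_X(n)$ of a bounded degree graph $X$ is the least $k$ such that every subgraph $\Gamma$ with at most $n$ vertices can be broken into components of size at most $|\Gamma|/2$ by deleting at most $k$ vertices.
\end{definition}

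We write $f\preceq g$ if $f(n)\le Cg(Cn)+C$ for some $C$. Up to this relation, the profile $\sep_G$ of a finitely generated group is well defined, and is monotone under passing to finitely generated subgroups.

Lazarovich--Le Coz \cite{LL} showed that a hyperbolic group with $\sep_G\preceq\log$ is virtually Fuchsian or splits over a virtually cyclic group. In the absence of $2$-torsion, they deduced that it has a finite hierarchy of such splittings. Hume--Mackay \cite{HM25} and Bensaid--Genevois--Tessera \cite{BGT} extended the splitting theorem to subpolynomial profiles.

The connectivity of a hyperbolic group is also measured by its \textbf{conformal dimension} $\Cdim\partial G$, the infimum of the $Q$ such that $\partial G$ is quasisymmetric to an Ahlfors $Q$-regular space. One has $\sep_G(n)\preceq n^{1-1/Q}$ for all $Q>\max(1,\Cdim\partial G)$ \cite{HMT}. By Carrasco--Mackay \cite{CM}, the groups with a hierarchy as above have conformal dimension at most $1$.

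So these structure theorems stop at conformal dimension $1$, and they take hyperbolicity as a hypothesis. This paper deals with both restrictions.

Above dimension $1$ one cannot hope for cyclic splittings, since there are groups with carpet boundary and conformal dimension arbitrarily close to $1$ \cite{BK}. We show that hierarchies nevertheless persist up to dimension $2$. A group is \textbf{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex \cite{HW}.

\begin{theoremA}\label{A}
Let $G$ be a hyperbolic group with $\Cdim\partial G<2$. Then $G$ is virtually special.
\end{theoremA}

The closest earlier result is due to Ha\"issinsky \cite{Hai}, who showed that such a group is virtually Kleinian when its boundary is planar. In general these groups were known to act properly on a Hilbert space \cite{Bou16}. Some hypothesis is needed, as there are infinite hyperbolic groups with property (T), and a hyperbolic group that is not residually finite has recently been announced \cite{OAI}.

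Theorem \ref{A} is proved in Section \ref{sA}. Here is an outline. Following Bourdon--Pajot \cite{BP}, the hypothesis gives functions of finite energy separating the boundary. Their translates define a Gaussian field on $G$ with invariant increments. A count of von Neumann dimensions, in the style of Gaboriau \cite{Gab}, shows that the field cannot be high all along a path that goes around the origin. The main step is a coupling which upgrades this: if we take many independent copies of the field, then on a distant path around the origin they cannot all be nearly constant. Cutting $G$ along level sets then gives an invariant percolation of density close to $1$ whose clusters are quasiconvex quasi-trees. We close up these random trees into periodic ones. This produces codimension one subgroups, enough of them to apply a theorem of Groves--Manning \cite{GM}.

The coupling is a version of L\'evy's transformation. It was suggested by the work on the Gaussian free field of Lupu--Werner \cite{LW} and Aru--Garban--Sep\'ulveda \cite{AGS}. Dense percolations are built from Hilbert space actions in \cite{MR}, and the closing argument follows Bowen \cite{Bow}. The last step is a strategy proposed by Haulmark--Manning \cite{HaM}.

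\begin{corollary}
Let $G$ be a hyperbolic group with $\Cdim\partial G<2$. Then $G$ is linear over $\Z$, residually finite and virtually torsion-free, and its quasiconvex subgroups are separable. A finite index subgroup of $G$ is built from trivial groups by finitely many amalgams and HNN extensions over quasiconvex subgroups.
\end{corollary}

\begin{proof}
These properties hold for virtually special hyperbolic groups \cite{HW,Wise}.
\end{proof}

In particular the description in \cite{CM} of the groups of conformal dimension $1$ holds, up to finite index, with no assumption on $2$-torsion. The limit set of a convex cocompact group is Ahlfors regular, of dimension equal to the critical exponent \cite{Bou95}, so we also get the following.

\begin{corollary}
A convex cocompact group of isometries of a proper $\mathrm{CAT}(-1)$ space with critical exponent less than $2$ is virtually special.
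\end{corollary}

We turn to the second restriction. Hume--Mackay \cite{HM20} proved that a finitely presented group that is not virtually free has at least logarithmic profile. They asked whether a finitely presented group with $\sep_G(n)=o(\sqrt n)$ must be hyperbolic. No non-hyperbolic example with logarithmic profile appears in the literature, even among quasi-transitive graphs \cite{MMS}. Section \ref{sB} answers the logarithmic case of their question, under a condition satisfied by all virtually torsion-free groups.

\begin{theoremA}\label{B}
Let $G$ be a finitely presented group with no infinite torsion subgroup. If $\sep_G(n)\preceq\log n$, then $G$ is hyperbolic. If moreover $G$ is one-ended, then it is virtually a surface group, or the fundamental group of a finite graph of virtually free groups with two-ended edge groups.
\end{theoremA}

As in \cite{LL}, the starting point is that a logarithmic cut meets most spheres in boundedly many points. Having no boundary at our disposal, we view these cross-sections as compactly supported cohomology classes, and find one with infinite stabilizer.

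The full question of Hume--Mackay is not settled here, and our methods leave the following open.

\begin{question}
Is every finitely presented group with subpolynomial separation profile hyperbolic?
\end{question}

\begin{question}
Is every hyperbolic group of conformal dimension exactly $2$ virtually special?
\end{question}

\section{Proof of Theorem \ref{A}}\label{sA}

We may assume that $G$ is non-elementary. Let $X$ be its Cayley graph for a finite symmetric generating set $S$. We write $o$ for the identity, $|x|=d(o,x)$, $B_r=\{|x|\le r\}$, $(y|z)_x$ for the Gromov product, and $[y,z]$ for any geodesic. Paths are sequences of adjacent vertices.

Fix $h>0$ with $|B_r|\le e^{hr}$, and a finite presentation with relators of length at most $\ell$. Fix an integer $\delta\ge1$ such that $(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta$, and such that points of $[x,y]$ and $[x,z]$ at the same distance $t\le(y|z)_x$ from $x$ are $\delta$-close. The letters $C,c$ denote positive constants depending only on these data and on the functions of Lemma \ref{test}.

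A \textbf{cut} is the set $\partial A$ of edges with exactly one endpoint in some $A\subset G$. A set of edges is a cut if and only if every relator loop crosses it an even number of times. A set of vertices is \textbf{$\ell$-connected} if any two of its points are joined inside it by steps of length at most $\ell$.

\begin{fact}[see \cite{Tim}]\label{conn}
If $A\subset G$ is connected and $U$ is a component of $X-A$, then the vertices of $U$ adjacent to $A$ form an $\ell$-connected set.
\end{fact}

\begin{proof}
Otherwise, split them into two non-empty parts more than $\ell$ apart. The edges of $\partial U$ ending in the first part are crossed evenly by every relator, so they form a cut. But since $A$ and $U$ are connected, some loop crosses them exactly once.
\end{proof}

The conformal dimension is only used through the next lemma.

\begin{lemma}\label{test}
There are $\phi_1,\dots,\phi_m:G\to\R$, $\alpha>0$ and an integer $R_0$ such that:
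\begin{enumerate}
\item[(i)] $\sum_{|y|\ge r}\sum_{y'\sim y}|\phi_i(y')-\phi_i(y)|^2\le Ce^{-2\alpha r}$ for all $i$ and $r\ge 0$;
\item[(ii)] if $|y|,|z|\ge R_0$ and $(y|z)_o\le\delta$, then $|\phi_i(y)-\phi_i(z)|\ge10$ for some $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho$ be an Ahlfors $Q$-regular metric on $\partial G$, with $Q<2$, quasisymmetric to a visual metric of parameter $\epsilon$. For $y\in G$, let $\pi(y)$ be the endpoint of a ray from $o$ passing within $C$ of $y$. Let $\mathcal B_y$ be the visual ball about $\pi(y)$ of radius $Ce^{-\epsilon|y|}$, with $C$ so large that it contains $\pi(y')$ for all $y'\sim y$. Put $r_y=\diam_\rho\mathcal B_y$.

By quasisymmetry, $\mathcal B_y$ contains a $\rho$-ball of radius $cr_y$. The balls $\mathcal B_y$ with $|y|=k$ have bounded overlap, so $\sum_{|y|=k}r_y^Q\le C$. Quasisymmetries of bounded uniformly perfect spaces are H\"older \cite[Chapter 11]{Hei}, so $r_y\le Ce^{-c|y|}$. Hence $\sum_{|y|=k}r_y^2\le Ce^{-c(2-Q)k}$, and (i) holds for $f\circ\pi$ whenever $f$ is $\rho$-Lipschitz.

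If $R_0$ is large, points $y,z$ as in (ii) satisfy $(\pi y|\pi z)_o\le C$, and so $\rho(\pi y,\pi z)\ge c$. We take for the $\phi_i$ large multiples of $\rho(\pi(\cdot),\zeta_i)$, where $\{\zeta_i\}$ is a finite $c/4$-dense set.
\end{proof}

By (i), $|\phi_i(y)-\phi_i(z)|\le Ce^{-\alpha(y|z)_o}$, so $\phi_i$ extends continuously to $G\cup\partial G$. Let $I_i(y)$ be the closed interval of centre $\phi_i(y)$ and radius $C_1e^{-\alpha|y|}$; it is a point if $y\in\partial G$. We choose $C_1$ so that the intervals of adjacent vertices meet, and so that $I_i(y)\subset I_i(x)$ whenever $x\in[o,y]$. We enlarge $R_0$ so that $C_1e^{-\alpha R_0}\le1/4$.

A random subset $P\subset G$ is \textbf{invariant} if its law is invariant under left translations. Its \textbf{density} is $\PP(o\in P)$. The next lemma says that a sparse invariant set rarely joins two different directions.

\begin{lemma}\label{sparse}
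For every $\eta>0$ there is $\epsilon>0$ with the following property. If $P$ is invariant of density at most $\epsilon$, then with probability at least $1-\eta$ there is a set $E\subset\R$ of measure less than $1$ such that, for all $i$ and all $y,z\in G\cup\partial G$, we have $|\phi_i(y)-\phi_i(z)|\le1$ whenever
\begin{itemize}
\item neither $I_i(y)$ nor $I_i(z)$ is contained in $E$, and
\item some $\ell$-connected subset of $P$ meets geodesics $[o,y]$ and $[o,z]$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the Hilbert space of square summable functions on oriented edges. Let $\Pi$ be the projection onto the closed subspace $\mathcal D$ of those of the form $df$. Let $F$ be the set of edges starting within $\ell$ of $P$, and let $\Pi'$ be the projection onto the closure of $\Pi(\ell^2F)$. For $\omega\in\mathcal D$, the element $\omega-\Pi'\omega$ of $\mathcal D$ vanishes on $F$.

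The polar decomposition of $\Pi1_F$ gives a partial isometry $J$, depending measurably and equivariantly on $P$, with $JJ^*=\Pi'$ and $J^*J\le1_F$. Summing over the edges $e$ starting at $o$, invariance gives
\[
\sum_e\E\|\Pi'1_e\|^2=\sum_e\E\|J^*1_e\|^2=\sum_e\E\|J1_e\|^2\le|S||B_\ell|\epsilon .
\]
Approximating $d\phi_i$ by finitely supported functions, we see that $\E\|\Pi'd\phi_i\|\to0$ as $\epsilon\to0$, uniformly in $P$. Write $\Pi'd\phi_i=df_i$ with $f_i(o)=0$. Then $\phi_i-f_i$ is constant on $\ell$-connected subsets of $P$.

Let $\kappa=(1-e^{-\alpha/2})/4$. Call $x$ \emph{$i$-heavy} if $|f_i(x')-f_i(x)|>\kappa e^{-\alpha|x|/2}$ for some $x'\sim x$. Let $E$ be the union of the $I_i(x)$ over all $i$ and all $i$-heavy $x$. Its measure is at most $2C_1\kappa^{-2}\sum_i\|df_i\|^2$. So for small $\epsilon$, with probability at least $1-\eta$, this measure is less than $1$ and $P$ misses $B_{R_0}$.

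Now let $y,z$ be as in the statement. The two geodesics contain no $i$-heavy vertex, so $|f_i|\le1/4$ on them. If they meet the $\ell$-connected set at $y'$ and $z'$, then $|\phi_i(y')-\phi_i(z')|=|f_i(y')-f_i(z')|\le1/2$. Finally $|\phi_i(y)-\phi_i(y')|\le1/4$ because $|y'|\ge R_0$, and likewise for $z$.
\end{proof}

We now define the Gaussian field. For an index $\iota=(g,i)\in G\times\{1,\dots,m\}$, write $g_\iota=g$ and $|\iota|=|g|$, and set
\[
\psi(y,z)_\iota=\phi_i(g^{-1}z)-\phi_i(g^{-1}y).
\]
This is additive along paths, and Lemma \ref{test} gives
\begin{align}
\Big(\sum_{d(g_\iota,y)\ge r}\psi(y,y')_\iota^2\Big)^{1/2}&\le Ce^{-\alpha r}&&\text{if }y\sim y',\label{decay}\\
\sum_{g_\iota=g}\psi(y,z)_\iota^2&\ge1&&\text{if }g\in[y,z],\ d(g,\{y,z\})\ge R_0.\label{nondeg}
\end{align}
Let $\xi_\iota$ be independent standard Gaussians, and put
\[
w(y)=\sum_\iota\psi(o,y)_\iota\,\xi_\iota .
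\]
The joint law of the increments $w(z)-w(y)$ is $G$-invariant.

\begin{definition}
A \textbf{detour around $x$} is a path whose endpoints satisfy $(y|z)_x\le\delta$. It is \textbf{strict} if $(y|z)_x=0$. We set
\[
\Phi_x(w)=\sup_\gamma\min_{y\in\gamma}\big(w(y)-w(x)\big)\in[0,\infty],
\]
where $\gamma$ ranges over the detours around $x$.
\end{definition}

\begin{lemma}\label{tail}
The function $p(t)=\PP(\Phi_o(w)>t)$ satisfies $p(t)\le Ce^{-ct^2}$.
\end{lemma}

\begin{proof}
We first show that $p(t)\to0$. Let $\theta$ be uniform in $(0,t)$ and independent of $w$. Let $P$ consist of the endpoints of the edges $yy'$ such that the closed interval between $w(y)$ and $w(y')$ meets $\theta+t\Z$. It is invariant, of density at most $C/t$. So, with probability tending to $1$, the conclusion of Lemma \ref{sparse} holds and $w\le t$ on $B_{R_0}$.

Suppose that, in addition, $w>t$ on a detour $\gamma$ around $o$. Then $\gamma$ avoids $B_{R_0}$, and for some $i$ the union of the $I_i(y)$, $y\in\gamma$, is an interval of length at least $10$. Hence there are $y,z\in\gamma$ with $I_i(y),I_i(z)\not\subset E$ and $|\phi_i(y)-\phi_i(z)|>1$. Let $A$ be the component of $o$ in $\{w<\theta\}$, and let $U$ be the component of $X-A$ containing $\gamma$. The vertices of $U$ adjacent to $A$ lie in $P$. They form an $\ell$-connected set meeting $[o,y]$ and $[o,z]$, which is a contradiction.

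To get the Gaussian bound, we find five independent detours inside a given one. Let $\gamma$ be a detour around $o$ avoiding $B_{R_0}$. Some $\phi_i$ varies by at least $10$ along $\gamma$, in steps of at most $1/2$. So $\gamma$ contains $y_1,\dots,y_5$ whose values are pairwise at least $1$ apart, and thus $(y_j|y_k)_o\le C_2$ for $j\ne k$. Fix an integer $r>\max(R_0,2C_2+4\delta+2)$. For $|x|=r$ let
\[
\mathcal O_x=\{z:(x|z)_o\ge r-1-\delta\},\qquad \mathcal U_x=\{g:(x|g)_o\ge r/2\}.
\]
Assume that $\gamma$ avoids $B_r$, and let $x_j\in[o,y_j]$ have $|x_j|=r$. The five sets $\mathcal U_{x_j}$ are disjoint. Follow $\gamma$ from $y_j$ towards another $y_k$, up to the first vertex $z_j$ with $(y_j|z_j)_o\le r$. This subpath lies in $\mathcal O_{x_j}$. It is a detour around $x_j$, since $x_j$ is $\delta$-close to $[y_j,z_j]$.

Write $w=w^x+\bar w^x$, where $w^x$ is the sum over the indices with $g_\iota\in\mathcal U_x$. If $v\in\mathcal O_x$ and $g\notin\mathcal U_x$, then $(v|g)_o<r/2+\delta$, so $d(v,g)\ge|v|-r$. By \eqref{decay}, the increments of $\bar w^x$ along the edges at $v$ have standard deviation at most $Ce^{-\alpha|v|}$. By a union bound, outside an event of probability $Ce^{-ct^2}$ they are all at most $te^{-\alpha|v|/2}$. Geodesics from $x$ to $\mathcal O_x$ stay in $\mathcal O_x$. Summing along them and rescaling $t$, we find a constant $K\ge|B_r|^5$ such that, outside an event of probability $Ke^{-ct^2}$,
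\[
|w|\le t/3\text{ on }B_r,\qquad|\bar w^x-\bar w^x(x)|\le t/3\text{ on }\mathcal O_x\text{ for all }|x|=r.
\]

Let $\mathcal E_x$ be the event that $w^x-w^x(x)>4t/3$ on some detour around $x$ contained in $\mathcal O_x$. It has probability at most $q(t):=p(t)+Ke^{-ct^2}$, and depends only on the $\xi_\iota$ with $g_\iota\in\mathcal U_x$. If $\Phi_o(w)>2t$ and the displayed bounds hold, then five of these events occur, with disjoint sets $\mathcal U_x$. Therefore
\[
q(2t)\le Kq(t)^5+2Ke^{-ct^2}.
\]
Let $b=1/(2K)$. As $q(t)\to0$, there is $t_0$ with $q(t_0)\le b$ and $4Ke^{-ct_0^2}\le b^4$. Induction gives $q(2^kt_0)\le b^{4^k}$, and the lemma follows.
\end{proof}

Let $u=(w_1,\dots,w_n):G\to\R^n$ consist of $n$ independent copies of $w$. Thus $u(y)=\sum\psi(o,y)_\iota\xi_\iota$, where from now on the $\xi_\iota$ are standard Gaussian vectors in $\R^n$. Say that $x$ is \textbf{$(M,D)$-bad} if some strict detour $\gamma$ around $x$ has $d(x,\gamma)\ge D$ and $\diam u(\gamma)\le M$. The following is the main step.

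\begin{proposition}\label{key}
There is $n$ such that, for every $M$,
\[
|B_{2D}|\cdot\PP\big(o\text{ is }(M,D)\text{-bad}\big)\longrightarrow0\quad\text{as }D\to\infty .
\]
\end{proposition}

\begin{proof}
Call an event \emph{rare} if its probability is $O(e^{-4hD})$. The implied constant may depend on $n$, whereas the constants $C,c$ do not. We shall discard $O(De^{hD})$ rare events, and show that for large $D$ the origin is then not bad.

Put $s=L\sqrt D$. If a vector $Z$ has at most $n$ independent coordinates, each with $\E e^{cZ_j^2}\le2$, then
\begin{equation}\label{star}
\PP(|Z|>s/10)\le2^ne^{-cL^2D/100}.
\end{equation}
We apply this only to centred Gaussians of variance at most $C$, and to variables controlled by Lemma \ref{tail}. So we can fix $L$, \emph{independently of $n$}, making all these events rare. We choose $n$ afterwards.

Call $x$ \emph{slow} if $|x|=D$ and $|u|\le s/2$ on every geodesic $[o,x]$.

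\begin{claim}\label{slow}
Outside rare events, if $\gamma$ witnesses that $o$ is bad, then every $x$ with $|x|=D$ on a geodesic from $o$ to a vertex of $\gamma$ is slow.
\end{claim}

\begin{proof}
By \eqref{star} we may assume that, for all $v\in B_D$, the vector with coordinates $\Phi_v(w_j)+\Phi_v(-w_j)$ has norm at most $s/10$. Let $y\in\gamma$. As $\gamma$ is strict, one of its endpoints $y'$ has $(y|y')_o\le\delta$. For $v$ on any geodesic $[o,y]$ we have $(y|y')_v\le(y|y')_o$, so the subpath from $y$ to $y'$ is a detour around $v$. Hence
\[
|w_j(y)-w_j(v)|\le M+\Phi_v(w_j)+\Phi_v(-w_j),
\]
and $|u(y)-u(v)|\le M\sqrt n+s/10$ if $|v|\le D$. Using this for $v$ and for $o$, we get $|u(v)|\le2M\sqrt n+s/5$. This is at most $s/2$ for large $D$.
\end{proof}

We now build from $u$ a scalar field that is high at all slow points. Fix $a\in\R^n$ with $|a|=2s$. Let $\nu(p)=(p-a)/|p-a|$, and let $\nu(a)$ be any unit vector. Set
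\[
u_k(y)=\sum_{|\iota|\le k}\psi(o,y)_\iota\xi_\iota,\qquad
\nu_\iota=\nu\big(u_{|\iota|-1}(g_\iota)\big),\qquad
\tilde\xi_\iota=-\langle\nu_\iota,\xi_\iota\rangle .
\]
Let $\mathcal F_k$ be generated by the $\xi_\iota$ with $|\iota|\le k$. Conditionally on $\mathcal F_{k-1}$, the $\tilde\xi_\iota$ with $|\iota|=k$ are independent standard Gaussians. So the whole family $(\tilde\xi_\iota)$ is independent and standard, and $\tilde w(y)=\sum\psi(o,y)_\iota\tilde\xi_\iota$ has the law of $w$.

\begin{claim}\label{high}
If $n$ is large enough then, outside rare events, $\tilde w(x)\ge s$ for every slow $x$.
\end{claim}

\begin{proof}
Fix $x$ with $|x|=D$ and a geodesic $o=x_0,\dots,x_D=x$. Write $\psi=\psi(o,x)$, $U_k=u_k(x)$ and $\Delta_k=U_k-U_{k-1}$, where $U_{-1}=0$. Let $\Delta_k^\perp$ be the component of $\Delta_k$ orthogonal to $\nu(U_{k-1})$.

The coefficients of $U_k-u(x_k)$ are $\psi(x_k,x)_\iota$ for $|\iota|\le k$, and $-\psi(o,x_k)_\iota$ for $|\iota|>k$. Summing \eqref{decay} along the geodesic, their $\ell^2$ norm is at most $C$. The same holds for $(\psi_\iota)_{|\iota|>D}$. By \eqref{star} we may assume that $|U_k-u(x_k)|\le s/10$ for all $k\le D$, and that $|\sum_{|\iota|>D}\psi_\iota\tilde\xi_\iota|\le s/10$.

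If $x$ is slow, the numbers $F_k=|U_k-a|$ then lie in $[s,3s]$. By Pythagoras,
\[
F_k-F_{k-1}\ge\langle\nu(U_{k-1}),\Delta_k\rangle+\frac{|\Delta_k^\perp|^2}{2F_k}.
\]
Summing over $0\le k\le D$ and using $F_D-F_{-1}\le s$, we get
\begin{equation}\label{ito}
\tilde w(x)\ge\frac1{6s}\sum_{k=0}^D|\Delta_k^\perp|^2-N-2s,\qquad
N=\sum_{|\iota|\le D}\psi_\iota\big\langle\nu_\iota-\nu(U_{|\iota|-1}),\xi_\iota\big\rangle .
\end{equation}

Conditionally on $\mathcal F_{k-1}$, the variable $|\Delta_k^\perp|^2$ has the law of $\sigma_k^2\chi^2_{n-1}$, where $\sigma_k^2=\sum_{|\iota|=k}\psi_\iota^2$. By \eqref{nondeg}, $\sigma_k\ge1$ for $R_0\le k\le D-R_0$. So for $n\ge4$ and $D$ large,
\begin{equation}\label{gain}
\PP\Big(\sum_k|\Delta_k^\perp|^2<nD/2\Big)\le e^{-cnD}.
\end{equation}

The error $N$ is the final value of a martingale with conditionally Gaussian increments. The sum of their conditional variances is
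\[
V=\sum_{|\iota|\le D}\psi_\iota^2\,|\nu_\iota-\nu(U_{|\iota|-1})|^2 .
\]
Since $|\nu(p)-\nu(p')|\le2|p-p'|/|p'-a|$, we have $V\le4W/s^2$ when all $F_k\ge s$, where
\[
W=\sum_{|\iota|\le D}\psi_\iota^2\,\big|u_{|\iota|-1}(g_\iota)-u_{|\iota|-1}(x)\big|^2 .
\]
Now $W$ is a sum of $n$ independent copies of $\|T\xi\|^2$, where $\xi$ is a standard Gaussian vector and $T$ has the entries
\[
T_{\iota\iota'}=\psi_\iota\,\psi(x,g_\iota)_{\iota'}\qquad(|\iota'|<|\iota|\le D),
\]
all others being zero. We estimate the block of $T$ with $|\iota|=k$ and $|\iota'|=k-t$.

Suppose that $|g|=k$ and $d(g,x_k)=r$. Then $d(g,x_j)$ is at least $|k-j|$ and at least $r-|k-j|$, hence at least $(r+|k-j|)/3$. By \eqref{decay}, the sum of $\psi_\iota^2$ over all such $g=g_\iota$ is at most $Ce^{-2\alpha r/3}$. Next apply \eqref{decay} along $[x,x_k]$ followed by $[x_k,g]$. The restriction of $\psi(x,g)$ to $\{|\iota'|=k-t\}$ has norm at most
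\[
Ce^{-\alpha t}+Cr\min(1,e^{-\alpha(t-r)})\le C(1+r)e^{-\alpha(t-r)/6}.
\]
Summing over $r$, the block has Hilbert--Schmidt norm at most $Ce^{-\alpha t/6}$. Hence $\|T\|\le C$ and $\|T\|_{HS}^2\le CD$. Diagonalizing $T^*T$ gives $\E e^{cW}\le e^{CnD}$, so $\PP(W>C_3nD)\le e^{-nD}$ for a constant $C_3$.

As $\E e^{tN-t^2V/2}=1$ for all $t$, we have $\PP(N>b,\,V\le v)\le e^{-b^2/(2v)}$. Thus
\begin{equation}\label{error}
\PP\Big(N>\frac{nD}{24s},\ V\le\frac{4C_3nD}{s^2}\Big)\le e^{-cnD}.
\end{equation}
For large $n$, the events in \eqref{gain} and \eqref{error} and the event $W>C_3nD$ are rare. Outside them, \eqref{ito} gives
\[
\tilde w(x)\ge\frac{nD}{24s}-2s=\Big(\frac n{24L^2}-2\Big)s,
\]
which is at least $s$ if $n\ge72L^2$.
\end{proof}

By \eqref{star} we may also assume that $\Phi_o(\tilde w)\le s/10$, and that $|\tilde w(x')-\tilde w(x)|\le s/10$ whenever $|x|=D$ and $d(x,x')\le\delta+2$.

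Suppose that $\gamma$ witnesses that $o$ is bad. Project its vertices along geodesics to the sphere of radius $D$. Consecutive projections are at most $\delta+2$ apart; join them by geodesics. The result is a detour around $o$. By the two claims, $\tilde w\ge9s/10$ on it, which contradicts $\Phi_o(\tilde w)\le s/10$.
\end{proof}

A \textbf{$\lambda$-tree} is an abstract tree $T$ whose vertex set is a subset of $G$, and whose path metric is $\lambda$-bi-Lipschitz to $d$.

\begin{proposition}\label{perc}
For every $\epsilon>0$ there are $\lambda$, an invariant random set $\Omega\subset G$ of density at least $1-\epsilon$, and a $\lambda$-tree $T_Z$ for each component $Z$ of $\Omega$, such that:
\begin{enumerate}
\item[(i)] $T_Z$ contains $Z$ and lies within $\lambda$ of $Z$, and the law of the collection of pairs $(Z,T_Z)$ is invariant;
\item[(ii)] each fixed $\zeta\in\partial G$ is almost surely not a limit point of any component.
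\end{enumerate}
\end{proposition}

\begin{proof}
We delete vertices in three stages, losing density at most $\epsilon/3$ each time.

Tile $\R^n$ by a grid of cubes of diameter $M$, translated by an independent uniform vector. Let $\Omega_0$ be the set of $y$ such that $u$ sends $y$ and all its neighbours to the same cube, and no vertex within $2D$ of $y$ is $(M,D)$-bad. This set is invariant. By Proposition \ref{key}, it has the required density if we choose first $M$ and then $D>\delta$ large.

We claim that, for every path $\gamma$ in $\Omega_0$ from $y$ to $z$ and every geodesic $[y,z]$,
\begin{equation}\label{bottle}
d(x,\gamma)<D\qquad\text{for all }x\in[y,z].
\end{equation}
Argue by induction on the length of $\gamma$. If $z'$ is its penultimate vertex, then $x$ is within $\delta+1$ of $[y,z']$, hence within $2D$ of $\gamma$. So $x$ is not bad. As $\gamma$ is a strict detour around $x$ with $\diam u(\gamma)\le M$, this proves \eqref{bottle}.

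Next, delete $y$ if some $z$ in its component has $d(y,z)\le2D$ but is not joined to $y$ in $\Omega_0$ by a path of length at most $L_1$. For large $L_1$ the loss is small. Call the result $\Omega_1$. For a component $Z$ of $\Omega_1$, let $Z^*$ be the graph on $Z$ joining points at distance at most $2D$. By \eqref{bottle}, $d_{Z^*}\le d\le2D\,d_{Z^*}$. Again by \eqref{bottle}, every path of $Z^*$ from $y$ to $z$ passes within $D+L_1$ of each point of $[y,z]$. By the Morse lemma, it passes uniformly close to the midpoint of a geodesic of $Z^*$ from $y$ to $z$. This is Manning's bottleneck criterion \cite{Man}, so $Z^*$ is quasi-isometric to a tree.

By Chen--Poulin--Tao--Tserunyan \cite[Theorem 1.1]{CPTT}, a locally finite Borel graph whose components are quasi-trees has the same components as some Borel forest. The group $G$ acts on our probability space, by shifting the $\xi_\iota$ and recentring the grid. This action preserves the measure and is essentially free. The graphs $Z^*$ define a Borel graph on the event $\{o\in\Omega_1\}$. We therefore get, measurably and equivariantly, a tree structure on each component of $\Omega_1$.

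Finally, delete $y$ if it has a neighbour $z$ in $Z^*$ such that the $d$-lengths of the edges of the tree path from $y$ to $z$ add up to more than $L_2$. For large $L_2$ the loss is small. Call the result $\Omega$, and let $T_Z$ be the subtree spanned by a component $Z$ of $\Omega$. It is the union of the tree paths between adjacent vertices of $Z$. So its edges have $d$-length at most $L_2$, and its vertices are within $L_2$ of $Z$ in both metrics. By \eqref{bottle}, two points $y,z\in Z$ are joined in $Z$ by $d(y,z)$ steps of length at most $2D$, so their tree distance is at most $L_2d(y,z)$. This proves (i).

For (ii), fix $y\in G$ and a ray $(x_k)$ from $y$ to $\zeta$. If $\zeta$ is a limit point of the component of $y$, then by \eqref{bottle} each $x_k$ is within $D+\delta$ of some $z$ with $|w_1(z)-w_1(y)|\le M$. By \eqref{nondeg}, the variance of $w_1(z)-w_1(y)$ is at least $d(y,z)-2R_0$. So the probability of this tends to $0$ as $k\to\infty$.
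\end{proof}

\begin{definition}
A \textbf{wall} is a partition $\{A,A^c\}$ of $G$ such that $\partial A$ is a finite union of orbits of a quasiconvex subgroup. Its \textbf{sides} are the disjoint open sets $\partial G-\overline{A^c}$ and $\partial G-\overline A$.
\end{definition}

Geodesics between points near $\zeta\in\partial G$ stay near $\zeta$. So the two sides cover the complement of the limit set of $\partial A$.

\begin{proposition}\label{walls}
Every continuum $K\subset\partial G$ with more than one point meets both sides of some wall.
\end{proposition}

\begin{proof}
After translating, $K$ contains both ends of a geodesic through $o$. Then some $\phi_i(K)$ is an interval of length at least $10$. Choose a Borel map $t\mapsto\zeta_t\in K$ on this interval with $\phi_i(\zeta_t)=t$.

Let $\epsilon\le1/4$ be given by Lemma \ref{sparse} for $\eta=1/4$, and let $\Omega$ be given by Proposition \ref{perc}. With positive probability, $o$ lies in a component $Z$ of $\Omega$ and the conclusion of Lemma \ref{sparse} holds for $P=G-\Omega$. By Fubini's theorem, we may assume that almost no $\zeta_t$ is a limit point of $Z$. Pick $t,t'\notin E$ with $|t-t'|>1$ such that $\zeta_t$ and $\zeta_{t'}$ are not limit points of $Z$. Rays from $o$ to these points eventually lie in components $U$ and $U'$ of $X-Z$. The vertices of $U$ adjacent to $Z$ lie in $P$, so Fact \ref{conn} and Lemma \ref{sparse} give $U\ne U'$.

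For every component $Z'$ of $\Omega$, select each component of $X-Z'$ independently with probability $1/2$. Let $\beta_{Z'}$ be the cut bounding the union of the selected ones. Each of its edges has an endpoint in $T_{Z'}$. With positive probability, the two rays above cross $\beta_Z$ with different parities. It remains to make this cut periodic.

For $R\ge\lambda$, the \emph{$R$-type} of a pair $(T,\beta)$ at $v\in T$ consists of the vertices and edges of $v^{-1}T$, and the edges of $v^{-1}\beta$, that lie in $B_R$. There are finitely many $R$-types. Let $\mu(\tau)$ be the expected number of components $Z'$ such that $o\in T_{Z'}$ and $(T_{Z'},\beta_{Z'})$ has type $\tau$ at $o$. It is at most $|B_\lambda|$. If $g$ is a neighbour of $o$ in $\tau$, let $\mu(\tau,g,\tau')$ count in the same way those which also have type $\tau'$ at $g$. Then
\begin{equation}\label{match}
\sum_{\tau'}\mu(\tau,g,\tau')=\mu(\tau),\qquad\mu(\tau,g,\tau')=\mu(\tau',g^{-1},\tau),
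\end{equation}
the second equation by invariance. Almost surely, all types that occur have positive weight. Fix a realization $(T,\beta)=(T_Z,\beta_Z)$ whose types at $o$ have positive weight, with two rays as above that cross $\beta$ with different parities.

\begin{claim}\label{close}
There is $\lambda'$ with the following property. For every $r$ there are a $\lambda'$-quasiconvex set $T'\subset G$, a cut $\beta'$ all of whose edges meet $T'$, and a subgroup preserving both with finitely many orbits, such that inside $B_r$ the set $T'$ is the vertex set of $T$ and $\beta'=\beta$.
\end{claim}

\begin{proof}
Assume that $r\ge\ell$, and take $R$ much larger than $r$. The system \eqref{match} is finite and homogeneous, with integer coefficients. So it has a solution $\mu'$ in non-negative even integers with the same support as $\mu$.

Take $\mu'(\tau)$ vertices of each type $\tau$. Give each of them one half-edge labelled $g$ for every neighbour $g$ of $o$ in $\tau$. By \eqref{match}, the half-edges can be glued in pairs so that a label $g$ at type $\tau$ is always glued to a label $g^{-1}$ at a type $\tau'$ with $\mu(\tau,g,\tau')>0$. In the resulting finite graph, let $Y$ be the component of a vertex having the type of $(T,\beta)$ at $o$.

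Multiplying labels along paths from this base vertex defines a map $\dev:\tilde Y\to G$ on the universal cover. It is equivariant for a homomorphism $\pi_1Y\to G$. For each vertex $v\in\tilde Y$, choose a pair $(T_v,\beta_v)$ having the type of $v$ at $\dev v$, where $T_v$ is a $\lambda$-tree and $\beta_v$ is a cut whose edges meet $T_v$. At the base vertex, choose $(T,\beta)$.

The pairs of adjacent vertices agree on the intersection of the two $R$-balls. So if $v,v'$ are at distance at most $j$, their pairs agree on the ball of radius $R-\lambda j$ about $\dev v$. It follows that, for $j\le R/(3\lambda)$, the map $\dev$ sends the $j$-ball about $v$ isomorphically onto the $j$-ball of $T_v$ about $\dev v$. By the local-to-global principle for quasigeodesics \cite[Chapter 3]{CDP}, for large $R$ the map $\dev$ is a quasi-isometric embedding, with constants depending only on $\lambda$ and $\delta$. So $T'=\dev\tilde Y$ is $\lambda'$-quasiconvex, with $\lambda'$ independent of $r$ and $R$.

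Let $\beta'$ be the union, over all $v$, of the edges of $\beta_v$ incident to $\dev v$. The image of $\pi_1Y$ preserves $T'$ and $\beta'$, with finitely many orbits. Every vertex of $T'$ or of $T_v$ within $r$ of $\dev v$ is of the form $\dev v'$, and the distance from $v$ to any such $v'$ is bounded independently of $R$. Hence, for large $R$, the pair $(T',\beta')$ agrees with $(T_v,\beta_v)$ on the $r$-ball about $\dev v$, for every $v$. Every relator loop meeting $\beta'$ lies in such a ball, so $\beta'$ is a cut.
\end{proof}

Choose $k$ such that, from time $k$ on, both rays are more than $\lambda'+\delta$ away from $T$. Apply the claim with $r>k+\lambda'+\delta$. The $k$th vertex of each ray is then more than $\lambda'+\delta$ away from $T'$. By quasiconvexity, every point of $T'$ has Gromov product at $o$ less than $k$ with every later vertex of the ray. So the rays avoid $T'$ from time $k$ on, and their endpoints are not limit points of $T'$. They cross $\beta'$ exactly where they cross $\beta$. Their endpoints are therefore on different sides of the wall defined by $\beta'$.
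\end{proof}

We shall use the following theorem, which builds on those of Agol \cite{Agol} and Wise \cite{Wise}.

\begin{theorem}[Groves--Manning {\cite[Theorems A and D]{GM}}]\label{gm}
Let a hyperbolic group act cocompactly on a $\mathrm{CAT}(0)$ cube complex with quasiconvex hyperplane stabilizers. Then the cell stabilizers are quasiconvex. If they are virtually special, so is the group.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
The continua containing both ends of some geodesic through $o$ form a compact set in the Hausdorff topology. Meeting both sides of a given wall is an open condition. By Proposition \ref{walls}, there are thus finitely many $G$-orbits of walls such that every continuum with more than one point meets both sides of one of these walls.

The stabilizer of a wall has finitely many orbits in the corresponding cut, so it is quasiconvex. Hence $G$ acts cocompactly on the dual $\mathrm{CAT}(0)$ cube complex \cite{Sag,HrW}, with quasiconvex hyperplane stabilizers.

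Let $H$ be a cell stabilizer. It is quasiconvex by Theorem \ref{gm}. Suppose that it is not virtually free. Then its limit set is not totally disconnected, so it meets both sides of one of our walls $\{A,A^c\}$. Pairs of fixed points of infinite order elements of $H$ are dense in the square of the limit set. So there are $g\in H$ and $j_0$ with $g^j\in A$ and $g^{-j}\in A^c$ for all $j\ge j_0$. In particular no non-trivial power of $g$ preserves the wall. Its translates by $g^i$, $|i|\le j-j_0$, are then distinct, and they all separate $g^{-j}$ from $g^j$. So $g$ has unbounded orbits in the cube complex, which is absurd.

All cell stabilizers are therefore virtually free, hence virtually special, and Theorem \ref{gm} applies.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{sB}

In this section $G$ is finitely presented, has no infinite torsion subgroup, and satisfies $\sep_G\preceq\log$. Baumslag--Solitar groups, including $\Z^2$, have profile at least $\sqrt n$ \cite{HMT}, so $G$ contains none of them.

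For $H\le G$, a set is \textbf{$H$-finite} if it lies in finitely many $H$-orbits. A set $A\subset G$ is \textbf{almost invariant over $H$} if $HA=A$ and $\partial A$ is $H$-finite.

\begin{proposition}\label{annulus}
Let $V\le G$ be finitely presented and one-ended. There are an infinite cyclic subgroup $H\le V$ and a set $A\subset G$, almost invariant over $H$, such that neither $V\cap A$ nor $V-A$ is $H$-finite.
\end{proposition}

We first deduce the theorem. We use the following form of the JSJ theorem, due to Dunwoody--Swenson \cite{DS} and Scott--Swarup \cite{SS}; see Guirardel--Levitt \cite[Section 4]{GL}.

\begin{theorem}\label{jsj}
A one-ended finitely presented group that is not virtually a closed surface group acts cocompactly on a tree, with two-ended edge stabilizers, so that the following holds. Every almost invariant set over a two-ended subgroup $H$ coincides, outside an $H$-finite set, either with a Boolean combination of the half-spaces associated with edges of the tree, or with the half-space associated with an immersed closed curve in the orbifold of a hanging vertex. The stabilizers of hanging vertices are virtually free.
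\end{theorem}

\begin{proof}[Proof of Theorem \ref{B}]
By Dunwoody's accessibility theorem \cite{Dun}, $G$ is a finite graph of groups with finite edge groups, whose vertex groups are finitely presented and have at most one end. So we may assume that $G$ is one-ended. If it is virtually a surface group then it is hyperbolic, since it contains no $\Z^2$.

Otherwise, consider the tree of Theorem \ref{jsj}. Its vertex groups are finitely presented. Suppose that one of them is not virtually free. Then it is not hanging, so it lies on one side of each half-space in Theorem \ref{jsj}, up to an $H$-finite set. By accessibility it contains a one-ended finitely presented subgroup $V$. This contradicts Proposition \ref{annulus}.

So $G$ is a finite graph of virtually free groups with two-ended edge groups. As it has no Baumslag--Solitar subgroup, it is hyperbolic by Bestvina--Feighn \cite{BF}.
\end{proof}

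\begin{proof}[Proof of Proposition \ref{annulus}]
Choose a finite presentation of $G$ containing one of $V$, with relators of length at most $\ell$. Let $X\supset X_V$ be the Cayley complexes. For an edge $e$, let $|e|$ be its distance to $o$ in $X$. Cochains have coefficients in $\Z/2$ and are identified with their supports. Constants may depend on $G$, $V$ and the presentation.

The group $V$ is neither virtually cyclic nor virtually $\Z^2$. By Gromov's polynomial growth theorem its growth is at least cubic. So, by \cite{CSC}, finite sets $U\subset V$ satisfy
\begin{equation}\label{iso}
|U|\le C|\partial_VU|^{3/2},
\end{equation}
where $\partial_V$ is the edge boundary in $X_V$.

Two finite $2$-cochains of $X$ are \emph{equivalent} if they differ by the coboundary of a finite $1$-cochain. A finite $2$-cochain is \emph{essential} if its restriction to $X_V$ is not the coboundary of a finite $1$-cochain of $X_V$. This depends only on its equivalence class.

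\begin{claim}\label{stab}
Some essential class has infinite stabilizer in $V$.
\end{claim}

\begin{proof}
For large $R$, let $\Gamma$ be the ball of radius $3R$ in the Cayley graph of $G$, and let $\Sigma\subset\Gamma$ be the ball of radius $R/2$ in that of $V$. By Dvo\v r\'ak--Norin \cite{DN}, the treewidth of $\Gamma$ is at most $15\sep_G(|\Gamma|)\le CR$. So we can delete $CR$ vertices in such a way that each remaining component contains at most half of $\Sigma$. As $|\Sigma|\ge cR^3$, some union $A_0$ of components contains between a quarter and three quarters of $\Sigma$. Let $\omega$ be its edge boundary in $\Gamma$. Then $|\omega|\le kR$ for a constant $k$, and $d\omega$ vanishes on the $2$-cells with boundary in $\Gamma$.

Say that two edges are \emph{linked} if they lie on a common $2$-cell. For an interval $J$, a \emph{strand over $J$} is a component of $\{e\in\omega:|e|\in J\}$ for this relation. For integers $r\in[R,2R]$ and $t\ge\ell$, let $n_t(r)$ be the number of strands over $[r-t,r+t]$ containing an edge with $||e|-r|\le\ell$. It is non-increasing in $t$, and its average over $r$ is at most $k(2\ell+1)$.

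Along a subsequence of radii $R$, these averages converge for every $t$, say to $\bar n_t$. Fix $t$ such that $\bar n_t-\bar n_{t'}<1/4$ for all $t'\ge t$, and put $D=4k(2t+1)$. Given $N$, call $r$ \emph{good} if $n_t(r)=n_{t+N}(r)$ and at most $D$ edges of $\omega$ have $||e|-r|\le t$. For large $R$ in the subsequence, at least half of the $r\in[R,2R]$ are good. So some interval $J_0\subset[R,2R]$ of $N$ consecutive integers contains at least $N/3$ good ones. Let $J$ be the $t$-neighbourhood of $J_0$.

For a strand $\sigma$ over $J$ and $r\in J_0$, define the \emph{cross-section} $b_r(\sigma)$ as follows. It is the $2$-cochain equal to $d\{e\in\sigma:|e|\le r\}$ on the cells having both an edge with $|e|\le r$ and an edge with $|e|>r$, and to zero elsewhere. Since $d\sigma$ vanishes on the cells all of whose edges lie over $J$,
\[
b_r(\sigma)+b_{r'}(\sigma)=d\{e\in\sigma:r<|e|\le r'\}\qquad(r<r'\text{ in }J_0).
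\]
So all cross-sections of $\sigma$ are equivalent.

Let $r\in J_0$ be good. As $[r-t,r+t]\subset J\subset[r-t-N,r+t+N]$, the edges of $\sigma$ with $||e|-r|\le\ell$ lie in a single strand over $[r-t,r+t]$. Hence $b_r(\sigma)$ has diameter at most $(D+2)\ell$. The $2$-cochains of this diameter that meet $X_V$ fall into finitely many $V$-orbits, which do not depend on $N$ or $R$.

Suppose that no $b_r(\sigma)$ is essential. At most $D$ of them are non-zero. By the finiteness just noted, each is, on $X_V$, the coboundary of a $1$-cochain $\eta_\sigma$ of bounded size at bounded distance from it. For large $R$ the $\eta_\sigma$ miss $\Sigma$. The restriction of $\{e\in\omega:|e|\le r\}$ to $X_V$, plus $\sum\eta_\sigma$, is then a finite cocycle of size at most $CR$. As $X_V$ is simply connected and one-ended, it equals $\partial_VU$ for a finite set $U$. Since $\Sigma$ is connected, $U\cap\Sigma$ is $\Sigma\cap A_0$ or $\Sigma-A_0$. Thus $|U|\ge cR^3$, which contradicts \eqref{iso} for large $R$.

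So some strand has essential cross-sections. Those at good radii more than $2\ell$ apart are non-zero with disjoint supports, hence distinct. We obtain $cN$ distinct equivalent essential cochains, lying in a fixed finite set of $V$-orbits. As $N$ is arbitrary, one of these orbits contains arbitrarily large families of equivalent essential cochains. The class of any of its members has infinite stabilizer.
\end{proof}

Let $b$ represent such a class. Its stabilizer is not a torsion group, so $gb+b=d\eta$ for some $g\in V$ of infinite order and some finite $1$-cochain $\eta$. The locally finite sum $\sum_{i\in\Z}g^i\eta$ is a cocycle, hence equal to $\partial A$ for some $A\subset G$. The element $g$ preserves $\{A,A^c\}$. Replacing $g$ by $g^2$ and $\eta$ by $\eta+g\eta$, we may assume that $gA=A$. So $A$ is almost invariant over $H=\langle g\rangle$.

Suppose that $V\cap A$ is $H$-finite, say $V\cap A=\bigsqcup_ig^iF$ with $F$ finite. On $X_V$, put $\theta=\eta+\partial_VF$. Then $\sum_{i\in\Z}g^i\theta=0$, so
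\[
\sum_{i\ge0}g^i\theta=\sum_{i<0}g^i\theta .
\]
The forward and backward translates of a finite set have finite overlap, so this cochain is finite. Its coboundary is $\sum_{i\ge0}g^i(gb+b)=b$ on $X_V$, although $b$ is essential. This contradiction shows that $V\cap A$ is not $H$-finite, and the same argument applies to $V-A$.
\end{proof}

\end{document}
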